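\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{open}[theorem]{Open problem}

\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\Ann{\operatorname{Ann}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\CLE{\mathrm{CLE}_6}
\newcommand\ind[1]{\mathbf 1\{#1\}}
\newcommand\eps{\varepsilon}
\newcommand\step[2]{\medskip\noindent\textbf{#1} \emph{#2}}

\begin{document}

\title[Random orientations of the square lattice]
{Universality and conformal invariance for random orientations of the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orient each edge of $\Z^2$ by a fair coin. We prove that the joint law of any
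finite family of directed crossing events has a conformally invariant scaling
limit, which differs from that of undirected percolation. All critical
resistor--diode networks with unbiased diodes share this limit, under a sharp
condition on the density of diodes. As a consequence, the correlation of
$\{A\to S\}$ and $\{S\to B\}$ is asymptotically non-negative for macroscopic
sets $A,S,B$. The universality rests on classical percolation estimates only.
For the existence and conformal invariance of the limit we also use the recent
theorem that undirected bond percolation converges to $\CLE$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Give each edge of a graph one of its two orientations, independently and with
equal probabilities. Write $\{A\to B\}$ for the event that a directed path leads
from the vertex set $A$ to the vertex set $B$. By a theorem of McDiarmid
\cite{McD}, this event has the same probability as $\{A\leftrightarrow B\}$ in
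bond percolation with parameter $\frac12$. Much less is known about the joint
law of several such events. Events with a common source are positively
correlated \cite{Lin,Nar}, but $\{a\to s\}$ and $\{s\to b\}$ can be correlated
either way \cite{AL,AJL1}. For sparse $G(n,p)$, Alm, Janson and Linusson
\cite{AJL2} traced the sign to a competition between two effects. Two paths may
need the same edge in opposite directions, which contributes negatively, or they
may share a subpath, which contributes positively.

We study the joint law on $\Z^2$, where the random orientation is critical, see
Grimmett \cite{Gri}. It is useful to place it in a family of models. Regard each
edge $e$ as a pair of opposite \emph{arcs}, and let $t=(t_e)$ with
$0\le t_e\le\frac12$. Under $\P_t$ the edges are independent. Both arcs of $e$
are open with probability $\frac12-t_e$, both are closed with probability
$\frac12-t_e$, and each of the two one-way states, the \emph{diodes}, has
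probability $t_e$. Thus $\P_0$ is critical bond percolation, $\P_{1/4}$ makes
all arcs independent, and $\P_{1/2}$ is the random orientation.

These are critical cases of Redner's resistor--diode networks \cite{Red}.
Simulations \cite{dN,NGZ} indicate that two-way connectivity in such models lies
in a universality class different from that of ordinary percolation, and Newman,
Grassberger and Ziff \cite{NGZ} find the same class for several ways of
directing the lattice. Liu, Rolla and Shi \cite{LRS} have rigorous results on
the threshold for two-way connectivity and on high dimensions. We know of no
earlier proof of universality, or of the existence of a scaling limit, in the
plane.

A \emph{channel} is a triple $T=(D,I,J)$. Here $D$ is a compact connected region
bounded by finitely many disjoint piecewise smooth Jordan curves without cusps,
and $I,J$ are disjoint non-empty finite unions of non-degenerate closed
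intervals of $\partial D$. The channel is \emph{rectilinear} if $\partial D$
consists of axis-parallel segments and all corners and all ends of $I$ and $J$
have rational coordinates. Let $X_T=X_T(n)$ be the indicator that there is an
open directed path from $nI$ to $nJ$ in $nD$, where a plane set stands for the
set of vertices within distance $1$ of it. Let $\alpha(n)$ be the probability in
critical percolation of four alternating arms from radius $1$ to radius $n$, and
put
\[
 m(n):=n^2\alpha(n).
\]
This is the order of the expected number of pivotal edges for a crossing, and it
grows at least as a power of $n$.

\begin{theorem}\label{T:limit}
Let $T_1,\dots,T_k$ be channels, $T_i=(D_i,I_i,J_i)$.
\begin{enumerate}
\item[(i)] In the randomly oriented square lattice, $(X_{T_1},\dots,X_{T_k})$
converges in distribution as $n\to\infty$. It has the same limit under
$\P_{t(n)}$ whenever $m(n)\inf_e t_e(n)\to\infty$.
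\item[(ii)] If $\varphi$ is a conformal map of a simply connected domain
containing every $D_i$, then the channels $\varphi T_1,\dots,\varphi T_k$ give
the same limit as $T_1,\dots,T_k$.
\item[(iii)] The limit is not that of undirected percolation. For every channel
$(D,I,J)$,
\[
 \liminf_{n\to\infty}\P_{1/2}\bigl(X_{(D,I,J)}=1,\ X_{(D,J,I)}=0\bigr)>0 .
\]
\end{enumerate}
\end{theorem}

Parts (i) and (ii) take as an input the convergence of the loops of
\emph{undirected} bond percolation on $\Z^2$ to $\CLE$. This is proved in the
recent preprint \cite{OAI} and is stated as (P4) below. Neither part (iii) nor
the following quantitative form of universality depends on it.

\begin{theorem}\label{T:univ}
Let $T_1,\dots,T_k$ be rectilinear channels and $F:=\prod_iX_{T_i}$. If
$t_e\ge\tau>0$ for all edges $e$, then
\[
 0\le \E_tF-\E_{1/2}F\le C\bigl(\tau\,m(n)\bigr)^{-c},
\]
where $c>0$ is absolute and $C$ depends only on the channels.
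\end{theorem}

Harris's inequality applies to $\P_{1/4}$, so the two theorems have the
following consequence.

\begin{corollary}\label{C:harris}
The limit law in Theorem \ref{T:limit} is positively associated. In the random
orientation, $\Cov(X_{T_1},X_{T_2})\ge-Cn^{-c}$ for any two rectilinear
channels.
\end{corollary}

For example, let $A,S,B$ be disjoint squares in the interior of a square
$\Omega$. The events $\{nA\to nS\}$ and $\{nS\to nB\}$ in $n\Omega$ are
crossings of channels, so their limiting covariance is non-negative. In this
sense the negative effect in \cite{AJL2} disappears on the square lattice.

\begin{remark}
The condition on $t$ is sharp. By \eqref{russo} and Lemmas \ref{L:lin} and
\ref{L:bdry} below, $|\E_tF-\E_0F|\le Cm(n)\sup_et_e$. If this tends to $0$,
the crossings behave as in undirected percolation.
\end{remark}

The proofs are given in Section \ref{S:pf}, and the lemmas that they use in
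Section \ref{S:lemmas}. There are three main ingredients.

\begin{description}
\item[Monotonicity and convexity] The derivative of $\E_tF$ in $t_e$ is minus
the probability that the crossings need $e$ in both directions. For two
crossings in the same graph, this probability is itself decreasing in all the
other parameters.
\item[An exponent larger than $2$] Such an edge sends out two mutually
unreachable arms, each of which can be travelled both ways. For $t=0$ this is
the four-arm event, with exponent less than $2$. We show that for $t>0$ the
exponent exceeds $2$, which gives Theorem \ref{T:univ}.
\item[Virtual edges] An undirected annulus crossed by exactly two clusters makes
its inside act as a single edge. By turning finitely many such edges into diodes
we get a model that is a function of macroscopic undirected percolation. Theorem
\ref{T:limit} follows by comparing the random orientation with this model from
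both sides.
\end{description}

The idea of deducing an exponent larger than $2$ from monotonicity and the
boundedness of an integrated derivative is due to Tassion and Vanneuville
\cite{TV}. They used it to reprove the sharp noise sensitivity theorem of
Garban, Pete and Schramm \cite{GPS10}, where the threshold $1/m(n)$ also
appears. Their argument relies on quasi-multiplicativity, which we do not have
for directed arms; we insert undirected annuli instead. We also use Kesten's
stability argument \cite{Kes}, and the exploration of an annulus by interfaces
as in \cite{GPS13}.

\begin{open}
The proof does not give the limit explicitly. What is the analogue of Cardy's
formula for the probability that a conformal rectangle is crossed in both
directions? Is the limiting covariance of $\{nA\to nS\}$ and $\{nS\to nB\}$
always strictly positive?
\end{open}

\section{Proofs of Theorems \ref{T:limit} and \ref{T:univ}}\label{S:pf}

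Distances are taken in the maximum norm, and radii are rounded to integers. Let
$\Lambda_r(z)$ be the box of radius $r$ around $z$. The annulus $\Ann_z(r,R)$
consists of the edges of $\Lambda_R(z)$ that are not in $\Lambda_r(z)$. The
letters $c,C$ denote positive constants that may change from line to line.

A \emph{path indicator} is a function $\ind{A\to B}$ on a finite graph, in which
some arcs may be fixed to be open or closed. We call the vertices of $A\cup B$
its \emph{terminals}. For an arc $x$, let $\nabla_xG$ be the value of the
function $G$ with $x$ open minus its value with $x$ closed. For an edge $e$ with
arcs $x,\bar x$, let $\Delta_e:=\nabla_x\nabla_{\bar x}$. By the definition of
$\P_t$,
\begin{equation}\label{russo}
 \frac{\partial}{\partial t_e}\E_tG=-\E_t\Delta_eG .
\end{equation}
Lemma \ref{L:lin} shows that $\Delta_eX=0$ for a path indicator $X$, and that
$\Delta_eF\in\{0,1\}$ for a product $F$ of path indicators. Hence $\E_tX$ does
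not depend on $t$, and $\E_tF$ is decreasing in $t$.

An arc, edge or box is \emph{pivotal} for $X$ if $X=1$ when it is entirely open
and $X=0$ when it is entirely closed. The probability of this is the difference
of the expectations of two path indicators, so it does not depend on $t$ either.

A \emph{two-way arm} in an annulus is the union of two open directed paths, one
crossing the annulus inwards and one outwards. Let $\cA_z(r,R)$ be the event
that $\Ann_z(r,R)$ contains disjoint two-way arms $U$ and $V$ such that no open
directed path in the annulus leads from $U$ to $V$ or from $V$ to $U$. For
$R\le r$ it is the sure event. It implies the same event for every annulus
nested between $\Lambda_r(z)$ and $\Lambda_R(z)$.

\subsection*{Facts about undirected percolation}
The facts (P1)--(P3) below concern $\P_0$. They are standard consequences of the
Russo--Seymour--Welsh (RSW) estimates and arm separation, see \cite{Kes,Nol},
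\cite[Appendix]{SS}, \cite[Chapter 6]{GS} and \cite[Section 3]{GPS13}. Let
$\alpha(r,R)$ be the probability of four alternating arms across $\Ann_0(r,R)$,
and put $\alpha(r):=1$ for $r\le1$.

\medskip\noindent
\textbf{(P1)} For $1\le r\le R$ we have $\alpha(r)\alpha(r,R)\asymp\alpha(R)$
and $\alpha(r,R)\ge c(r/R)^{2-c}$. Hence
\begin{equation}\label{m}
 c\Bigl(\frac Rr\Bigr)^{c}\le\frac{m(R)}{m(r)}\le C\Bigl(\frac Rr\Bigr)^2,
 \qquad \sum_{f\subset\Lambda_r(z)}\alpha(|f-z|)\le Cm(r),
\end{equation}
where the sum is over edges $f$.

\medskip\noindent
\textbf{(P2)} From radius $r$ to radius $R\ge2r$, one arm has probability at
most $\min(1-c,C(r/R)^c)$. Three alternating arms in a half-plane have
probability at most $C(r/R)^2$. Six alternating arms in the plane have
probability at most $C(r/R)^{2+c}$.

\medskip
Suppose that $R\ge2r$ and that $t=0$ on $\Ann_z(r,R)$. To \emph{trace} this
annulus is to follow every interface between open and dual open edges, starting
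from the outer boundary, until it returns there or reaches $\Lambda_r(z)$. Given
$\theta>0$, call the annulus \emph{good} if exactly four interfaces reach
$\Lambda_r(z)$ and their endpoints are more than $\theta r$ apart.

A good annulus is crossed by exactly two of its open clusters, say $W_1$ and
$W_2$. The tracing determines which outer boundary vertices are connected in the
annulus, and which of them lie in $W_1$ and in $W_2$. So, whatever the
parameters in $\Lambda_r(z)$ are, the untraced edges affect the outside only
through the events $\{W_1\to W_2\}$ and $\{W_2\to W_1\}$ in $\Lambda_R(z)$. We
regard these events as the two arcs of a \emph{virtual edge}.

\medskip\noindent
\textbf{(P3)} For each $\theta>0$ there are $r_\theta\ge1$ and $c_\theta>0$ such
that, for $r\ge r_\theta$,
\begin{equation}\label{bad}
 \P_0(\text{at least four interfaces cross, and the annulus is not good})
 \le C(r/R)^{2+c}+C\theta^c .
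\end{equation}
Given the tracing of a good annulus, each edge of $\Lambda_{r/2}(z)$ is pivotal
for $\{W_1\leftrightarrow W_2\}$ with probability at least $c_\theta\alpha(r)$.
(The tracing leaves a domain bounded by two open and two dual paths, which meet
at the four endpoints. RSW crossings around the endpoints attach these paths to
four separated arms from the edge.) This lower bound also holds, uniformly, for
images of the annulus under maps that are $C^1$-close to similarities. Likewise,
for a fixed channel, each edge of $nD$ at distance at least $cn$ from the
boundary is pivotal for $X_T$ with probability at least $c'\alpha(n)$.

\medskip\noindent
\textbf{(P4)} The collection of all interface loops of critical bond percolation
on $n^{-1}\Z^2$ converges in law to the nested whole-plane $\CLE$
\cite[Theorem 1.1(ii), $q=1$]{OAI}. Here two collections are $\eps$-close if
their loops of spherical diameter more than $\eps$ can be matched, as curves,
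within uniform distance $\eps$. The same limit arises for site percolation on
the triangular lattice, where moreover the loops in a Jordan domain have a
conformally invariant limit \cite{Smi,CN}.

\subsection*{Proof of Theorem \ref{T:univ}}
We prove a slightly more general bound, which is needed later. Fix a small
absolute constant $\kappa>0$. Call a parameter vector $w$ \emph{$L$-spread} if
it is invariant under translation by $p\Z^2$ for some integer $p\le L$, and if
for all $z$ and all $r\ge L$
\begin{equation}\label{spread}
 \sum_{f\subset\Lambda_r(z)}w_f\ge\frac{\kappa r^2}{m(L)},\qquad
 \sum_{f\subset\Lambda_r(z)}w_f\,\alpha(|f-z|)\le\frac{m(r)}{\kappa\,m(L)} .
\end{equation}
We claim that if $w$ is $L$-spread, $L\le n$ and $t\ge w$, then
\begin{equation}\label{general}
 0\le\E_tF-\E_{1/2}F\le C(L/n)^c .
\end{equation}
To deduce the theorem, take the least $L$ with $m(L)\ge1/\tau$. By \eqref{m},
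the constant $w=1/m(L)$ is $L$-spread, and $m(L)\le C/\tau$. If $L\le n$, then
$\tau m(n)\le C(n/L)^2$ and \eqref{general} gives the result. If $L>n$, then
$\tau m(n)\le C$ and the upper bound is trivial.

The lower bound in \eqref{general} is the monotonicity noted above. For the
upper bound write $X_i:=X_{T_i}$. Partition the edges into blocks indexed by
$z\in L\Z^2$, with block $z$ contained in $\Lambda_L(z)$. Raise the parameters
to $\frac12$ one block at a time; they stay at least $w$ throughout. Let
$B_z^{ij}$ be the event that $\Delta_e(X_iX_j)=1$ for some edge $e$ of
$\Lambda_L(z)$ and some choice of the states in $\Lambda_L(z)$. It depends only
on the edges outside this box. By \eqref{russo} and Lemma \ref{L:lin}, applied
conditionally on those edges, the step at $z$ changes $\E F$ by at most
$\sum_{i\ne j}\P(B_z^{ij})$.

Fix $i,j$, and a $z$ such that $\Lambda_L(z)$ meets both $nD_i$ and $nD_j$. Let
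$d\in\{4L,8L,16L,\dots\}$ be minimal such that $z$ is within distance $d$ of
$n\partial D_i\cup n\partial D_j$, say of $n\partial D_i$. Choose a point $y$
with $|y-z|\le2d$ from a fixed $d$-net of $n\partial D_i$. By Lemma
\ref{L:arms}, $B_z^{ij}$ implies $\cA_z(L,d/4)$. It also implies that
$\Lambda_{3d}(y)$ is pivotal for $X_i$. These two events are independent, so
Lemma \ref{L:main} gives
\[
 \P(B_z^{ij})\le C(L/d)^{2+c}\,
 \P_0\bigl(\Lambda_{3d}(y)\text{ is pivotal for }X_i\bigr).
\]
Each $y$ is used by $O((d/L)^2)$ points $z$. By Lemma \ref{L:bdry}, the total
change is therefore at most $C\sum_d(L/d)^c(d/n)^c$, summed over the dyadic
values $4L\le d\le Cn$. This is at most $C(L/n)^{c/2}$, which proves
\eqref{general}. \qed

\subsection*{Proof of Theorem \ref{T:limit}}
For (iii), let $X$ and $\bar X$ indicate the crossings in the two directions.
Choose a box of radius $r\asymp n$ well inside $nD$. Apply Lemma \ref{L:oneway}
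and the last statement of (P3), with $\tau m(r)$ equal to a small constant. This
gives a parameter vector $t$ with $\E_tX-\E_t(X\bar X)\ge c$ for large $n$.
Raising $t$ to $\frac12$ can only increase the left-hand side.

We turn to (i) and (ii). The law of a vector of indicators is determined by the
expectations of the products of its entries, so it suffices to consider
$F:=\prod_iX_{T_i}$ and $F^\varphi:=\prod_iX_{\varphi T_i}$. Assume first that
the channels are rectilinear. We shall prove that
\begin{equation}\label{goal}
 \limsup_{n\to\infty}\E_{1/2}F^\varphi\le\liminf_{n\to\infty}\E_{1/2}F .
\end{equation}

Let $\eps>0$. We choose constants $\lambda,K,\theta,s_0,N$ in this order, with
$K$ and $N$ integers, and then let $n\to\infty$. Put
$L:=\lfloor\lambda n\rfloor$, where $\lambda$ is so small that the bound in
\eqref{general} is at most $\eps$. Let $N$ be a large multiple of all the
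denominators in the channels, and put $p:=\lfloor n/N\rfloor$ and $r:=p/(4K)$.
At each point $z\in p\Z^2+(\lfloor p/2\rfloor,\lfloor p/2\rfloor)$ place a
\emph{collar} $\Ann_z(r,p/4)$ and a \emph{core} $\Lambda_{r/8}(z)$. For large
$n$, no box $\Lambda_{p/4}(z)$ meets any $n\partial D_i$. Only the collars
inside $\bigcup_inD_i$ affect $F$, and their number does not depend on $n$.

\step{Step 1.}{Confining the diodes to the cores.}
Let $w:=K^2/m(L)$ on the cores and $w:=0$ elsewhere. The cores have density of
order $K^{-2}$, so the first condition in \eqref{spread} holds. In the second
condition, the edges within distance $2p$ of the centre contribute at most
$CK^2m(p)/m(L)$. This is at most $1$ if $N$ is large. The remaining edges
contribute, up to an absolute factor, no more than for the constant $1/m(L)$.
Thus $w$ is $L$-spread, with $\kappa$ independent of $K$, and
\[
 \E_wF\le\E_{1/2}F+\eps .
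\]

\step{Step 2.}{Keeping only the good collars.}
Trace all the collars, and then lower the parameter to $0$ in every core whose
collar is not good. We apply \eqref{russo} conditionally on the tracings. If
$\Delta_eF=1$, then $e$ is pivotal for some $X_{T_i}$, and the conditional
probability of this does not depend on the parameters. So $\E F$ increases by at
most
\[
 \sum_i\sum_ew_e\,\P_0(e\text{ is pivotal for }X_{T_i},
 \text{ and the collar around $e$ is not good}).
\]
This event implies three independent events: four arms from $e$ to distance
$r/2$, the event in \eqref{bad} for the collar, and the pivotality of
$\Lambda_p(z)$. By Lemma \ref{L:bdry} and \eqref{m}, the sum is at most
\[
 C\,\frac{K^2}{m(L)}\,m(r)\,(K^{-2-c}+\theta^c)\,\frac{m(n)}{m(p)}
 \le C\lambda^{-2}(K^{-c}+K^2\theta^c).
\]
We make this at most $\eps$ by taking $K$ large and then $\theta$ small, outside
the countable set in Lemma \ref{L:cont}.

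\step{Step 3.}{Standardizing the virtual edges.}
Condition on the tracings. The virtual edges of the good collars are independent
of each other and of the rest of the configuration. Both arcs of a virtual edge
$g$ are open with the same probability $\pi_g$, which does not depend on the
parameters in its core. Hence its states (two-way, closed, and the two one-way
states) have probabilities
\[
 \pi_g-s_g,\quad 1-\pi_g-s_g,\quad s_g,\quad s_g
\]
for some $s_g$. By (P3), Lemma \ref{L:oneway} and continuity, there is an
$s_0=s_0(\theta)>0$ such that $s_g=s_0$ is achieved by a suitable parameter in
the core, depending on the tracing. Let $\Phi_n$ be the expectation of $F$ when
these parameters are used in the good cores, and all other parameters are $0$.

In the model of Step 2, Lemma \ref{L:oneway} gives $s_g\le CK^2m(r)/m(L)$, which
is at most $s_0$ if $N$ is large. Formula \eqref{russo} and Lemma \ref{L:lin}
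apply to virtual edges, with $s_g$ in place of $t_e$. So raising every $s_g$ to
$s_0$ lowers $\E F$, and
\begin{equation}\label{upper}
 \Phi_n\le\E_{1/2}F+2\eps .
\end{equation}

\step{Step 4.}{The image under $\varphi$.}
Map the relevant collars by $x\mapsto n\varphi(x/n)$. In deciding whether an
image collar is good, we map the endpoints of its interfaces back before
measuring their distances. For large $N$ the map is close to a similarity on
each box $\Lambda_{p/4}(z)$, so (P3) applies. As a core we use a lattice box of
comparable size in the middle of the image. If $s_0(\theta)$ was chosen small
enough, we can again achieve $s_g=s_0$ for every good collar. Let
$\Phi_n^\varphi$ be the resulting expectation of $F^\varphi$.

Now raise the parameters to $\frac12$, first in all cores, conditionally on the
tracings, and then everywhere. By monotonicity,
\begin{equation}\label{lower}
 \E_{1/2}F^\varphi\le\Phi_n^\varphi .
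\end{equation}

\step{Step 5.}{Passing to the limit.}
The \emph{network} of an undirected configuration is the following finite list
of data:
\begin{itemize}
\item which collars are good, and which of their virtual edges are open;
\item for each $i$, which pairs among $nI_i$, $nJ_i$ and the clusters $W_1,W_2$
of the good collars are joined by an open path in $nD_i$ that uses no edge of
the inner box of a good collar.
\end{itemize}
The second item determines $F$ as a function of the states of the virtual edges.
If every $s_g$ is $0$, the model is $\P_0$. Changing $s_g$ from $0$ to $s_0$ has
the same effect on an expectation as applying $1-s_0\Delta_g$ to the integrand.
Therefore
\begin{equation}\label{network}
 \Phi_n=\E_0\Bigl[\,\prod_{g\text{ good}}(1-s_0\Delta_g)\,F\Bigr].
\end{equation}
This is the $\P_0$-expectation of a fixed function of the network, and
$\Phi_n^\varphi$ is the expectation of the same function of the image network.
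By Lemma \ref{L:cont}(i), $\Phi_n$ and $\Phi^\varphi_n$ converge to the same
limit. Together with \eqref{upper} and \eqref{lower}, this proves \eqref{goal}.

\medskip
Taking $\varphi$ to be the identity in \eqref{goal} shows that $\E_{1/2}F$
converges. With Theorem \ref{T:univ}, this gives (i) for rectilinear channels.

For general channels, take $T_i^\pm$ from Lemma \ref{L:cont}(ii). Since
$\E_t(X_{T_i^+}-X_{T_i^-})$ does not depend on $t$, part (i) follows on letting
$\eps\to0$. Moreover, \eqref{goal} for the channels $T_i^+$ gives
$\lim\E_{1/2}F^\varphi\le\lim\E_{1/2}F+k\eps$. The same argument for
$\varphi^{-1}$ gives the opposite inequality, and (ii) follows. \qed

\section{Lemmas}\label{S:lemmas}

The first two lemmas hold on every finite graph. The identity $\Delta_eX=0$ is
the observation behind McDiarmid's theorem \cite{McD}.

\begin{lemma}\label{L:lin}
Let $X_1,\dots,X_k$ be path indicators, possibly in different subgraphs, and let
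$F=\prod_iX_i$. Then $\Delta_eX_i=0$ and $\Delta_eF\in\{0,1\}$. If
$\Delta_eF=1$, then $\Delta_e(X_iX_j)=1$ for some $i\neq j$. The latter means
that one arc of $e$ is pivotal for $X_i$ and the other arc is pivotal for $X_j$.
\end{lemma}

\begin{proof}
Let $e=uv$ and $X_i=\ind{A\to B}$. Suppose that $X_i=0$ when both arcs of $e$
are closed and $X_i=1$ when both are open. A self-avoiding path uses only one
arc of $e$, so one arc suffices, say the arc from $u$ to $v$. Then $A\to u$
without using $e$. If the other arc also sufficed, we would have $u\to B$, and
hence $A\to B$, without using $e$. So, given the other edges, $X_i$ is either
constant or the indicator of a single arc of $e$. In particular $\Delta_eX_i=0$.

It follows that $F$ is a constant, the indicator of one arc, or the product of
the indicators of both arcs. We have $\Delta_eF=1$ in the last case and
$\Delta_eF=0$ in the others.
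\end{proof}

\begin{lemma}\label{L:convex}
If $X$ and $Y$ are path indicators in the same graph, then
$\Delta_f\Delta_e(XY)\ge0$ for all edges $e\ne f$. Hence $\E_t\Delta_e(XY)$ is
decreasing in $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:lin}, $X$ and $Y$ are affine functions of the two arc indicators
of each edge. Thus
\[
 \Delta_f\Delta_e(XY)=\sum_{x,y}(\nabla_y\nabla_xX)(\nabla_{\bar y}\nabla_{\bar x}Y),
\]
summed over the arcs $x$ of $e$ and $y$ of $f$. Each factor lies in
$\{-1,0,1\}$ and depends only on the other edges. By symmetry it suffices to
rule out $\nabla_y\nabla_xX=1$ together with
$\nabla_{\bar y}\nabla_{\bar x}Y=-1$.

Delete $e$ and $f$. The first equation says that $X$ needs both $x$ and $y$. A
path for $X$ passes them in some order, say $x$ first, so the head of $x$
reaches the tail of $y$. Write $Y=\ind{A\to B}$. The second equation says that
$A\not\to B$, but that each of $\bar x$ and $\bar y$ alone creates such a path.
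Hence $A$ reaches the tail of $\bar x$, which is the head of $x$. Also the head
of $\bar y$, which is the tail of $y$, reaches $B$. Joining the three paths
gives $A\to B$, a contradiction.
\end{proof}

\begin{lemma}\label{L:arms}
Let $X$ and $Y$ be path indicators whose graphs contain $\Lambda_R(z)$ and have
no terminals in its interior. If $\Delta_e(XY)=1$ for an edge $e$ of
$\Lambda_r(z)$, then $\cA_z(r,R)$ occurs. This remains true if the inside of
$\Lambda_r(z)$ is replaced by any other graph, the same for $X$ and $Y$.
\end{lemma}

\begin{proof}
Write $X=\ind{A\to B}$ and $Y=\ind{A'\to B'}$, and delete $e$. We may name its
endpoints $u,v$ so that $A\to u$, $v\to B$ and $A\not\to B$ in the graph of $X$,
while $A'\to v$, $u\to B'$ and $A'\not\to B'$ in the graph of $Y$.

Take the path from $A$ to $u$ after its last visit to the boundary of
$\Lambda_R(z)$, and the path from $u$ to $B'$ up to its first such visit. These
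pieces lie in both graphs and contain a two-way arm $U$. Each vertex of $U$ is
reached from $A$ in the graph of $X$, and reaches $B'$ in the graph of $Y$. In
the same way $v$ gives a two-way arm $V$, whose vertices are reached from $A'$
and reach $B$. A path in the annulus from $U$ to $V$ would give $A\to B$, and
one from $V$ to $U$ would give $A'\to B'$.
\end{proof}

To apply Lemma \ref{L:convex} to arm events we need a small set of possible
terminals. Consider an annulus $\Ann_z(r,2r)$. By Lemma \ref{L:lin} and (P2), it
is crossed inwards with probability at most $1-c$, for every $t$. By the van den
Berg--Kesten--Reimer inequality \cite{Rei}, it has $j$ vertex-disjoint inward
crossings with probability at most $(1-c)^j$. The same holds for outward
crossings. Menger's theorem thus gives a vertex set $M$, determined by the
configuration in the annulus, such that
\begin{equation}\label{menger}
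 M\text{ meets every directed crossing of the annulus},\qquad \E_t|M|^4\le C .
\end{equation}

\begin{lemma}\label{L:mono}
If $t'\le t$ and $r\ge1$, then
\begin{equation}\label{mono}
 \P_t(\cA_z(r,R))\le C\,\P_{t'}(\cA_z(2r,R/2)).
\end{equation}
Moreover, let $X,Y$ be as in Lemma \ref{L:arms}, let $e$ be an edge at $z$, and
let $f\ne e$ be an edge of $\Lambda_{R/2}(z)$. Then for all $t$, also
conditionally on the edges outside $\Lambda_R(z)$,
\begin{equation}\label{moments}
 \E_t\Delta_e(XY)\le C\alpha(R),\qquad
 \E_t\Delta_f\Delta_e(XY)\le C\alpha(|f-z|)\,\alpha(R).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{mono} we may assume $R>4r$. Condition on $\Ann_z(r,2r)$ and
$\Ann_z(R/2,R)$, and let $M_1$ and $M_2$ be their sets from \eqref{menger}.
Choose $u',u'',v',v''\in M_1$ and $a,b,a',b'\in M_2$. Add to $\Ann_z(r,R)$ two
new vertices $u,v$, an edge $e_*=uv$, and four open arcs $u'\to u\to u''$ and
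$v'\to v\to v''$. In this graph let
\[
 Z:=\Delta_{e_*}\bigl(\ind{a\to b}\,\ind{a'\to b'}\bigr).
\]

Suppose that $\cA_z(r,R)$ occurs, with arms $U$ and $V$. The inward path of $U$
visits some $a\in M_2$ and later some $u'\in M_1$. Its outward path visits some
$u''\in M_1$ and later some $b'\in M_2$. Choose $a',v'$ and $v'',b$ on $V$ in
the same way. The four added arcs create no path between $U$ and $V$, so $Z=1$
for this choice.

Conversely, for any choice, $Z=1$ implies $\cA_z(2r,R/2)$ by Lemma \ref{L:arms}.
By Lemma \ref{L:convex}, the conditional expectation of $Z$ can only increase
when $t$ is replaced by $t'$ in the middle annulus. It is therefore at most
$\P_{t'}(\cA_z(2r,R/2))$. Summing over the $|M_1|^4|M_2|^4$ choices and using
\eqref{menger} gives \eqref{mono}.

Under $\P_0$ the event $\cA_z$ implies four alternating arms. Taking $t'=0$, we
get $\P_t(\cA_z(r,R))\le C\alpha(r,R)$. With Lemma \ref{L:arms}, this gives the
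first bound in \eqref{moments}.

Put $\rho:=|f-z|$ and let $y$ be an endpoint of $f$. If
$\Delta_f\Delta_e(XY)\ne0$, then $\Delta_e(XY)=1$ for some state of $f$, and
$\Delta_f(XY)=1$ for some state of $e$. Hence the independent events
$\cA_z(1,\rho/3)$, $\cA_y(1,\rho/3)$ and $\cA_z(2\rho+2,R)$ all occur. By (P1),
this has probability at most $C\alpha(\rho)\alpha(R)$.
\end{proof}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{L:main}
If $w$ is $L$-spread and $t\ge w$, then $\P_t(\cA_z(L,R))\le C(L/R)^{2+c}$ for
all $z$ and all $R\ge L$.
\end{lemma}

\begin{proof}
We use a large constant $K$ and small constants $\theta$ and $\eta$, chosen in
this order. They are unrelated to the constants in the proof of Theorem
\ref{T:limit}. For $i\ge0$ put
\[
 \ell_i:=K^ir_\theta L,\qquad \sigma_i:=\eta\,m(L)/m(\ell_i).
\]
By \eqref{m} we may assume that $\sigma_0\le1$ and $\sigma_{i+1}\le\sigma_i/2$.
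For $R\ge\ell_i$ define
\[
 h_i(R):=\sup\bigl\{\P_t(\cA_z(\ell_i,R)):z\in\Z^2,\ t\ge\sigma_iw\bigr\},
 \qquad q_i(R):=(R/\ell_i)^2h_i(R).
\]
In parts (i)--(v) we show that $Q(R):=\sum_{i:\,\ell_i\le R}q_i(R)$ is bounded.
In part (vi) we deduce the lemma. The constants $C$ in (i)--(iv) do not depend
on $K,\theta,\eta$.

\step{(i)}{A bounded integral.}
Fix $R$ and put $d:=R/32$. For $0\le\sigma\le1$, let $t^\sigma$ equal $\sigma w$
on $\Lambda_{2d}(0)$ and $0$ elsewhere. Let $M$ be the set from \eqref{menger}
for $\Ann_0(2d,4d)$, and let
\[
 H:=\sum_{a,b,a',b'\in M}\ind{a\to b}\,\ind{a'\to b'},
\]
with paths taken in $\Lambda_{4d}(0)$. The set $M$ does not depend on the edges
of $\Lambda_{2d}(0)$, so $\Delta_eH\ge0$ for these edges. By \eqref{russo},
\begin{equation}\label{integral}
 \int_0^1\sum_{e\subset\Lambda_d(0)}w_e\,\E_{t^\sigma}\Delta_eH\,d\sigma
 \le\E_0H\le\E_0|M|^4\le C .
\end{equation}

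Now fix $i$ with $\ell_{i+1}\le d$, and write $\ell:=\ell_i$ and
$h:=h_{i+1}(d)$. Fix also $\sigma\in[\sigma_{i+1},\sigma_i]$ and an edge $e$ of
$\Lambda_d(0)$, with an endpoint $u$. Let $t'$ be obtained from $t^\sigma$ by
putting the parameters in $\Lambda_{K\ell/2}(u)$ equal to $0$. The event
$\cA_u(K\ell,d)$ does not depend on that box. So it has probability at most $h$
for all parameters between $t'$ and $t^\sigma$.

\step{(ii)}{Inserting an undirected annulus.}
Let $t\ge\sigma_iw$ and let $z$ be arbitrary. Since $w$ is periodic, we may
translate $t$ and $z$ so that $|z-u|\le\ell$. Then $\cA_z(\ell,R)$ implies
$\cA_u(2\ell,R/2)$. As $t'\le t$, \eqref{mono} gives
$h_i(R)\le C\P_{t'}(\cA_u(4\ell,8d))$.

Under $\P_{t'}$ the annulus $\Ann_u(4\ell,K\ell/2)$ is undirected. Let
$\mathcal G$ be the event that it is good. The event $\cA_u(4\ell,8d)$ implies
that at least four interfaces cross this annulus. It also implies the
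independent event $\cA_u(K\ell,d)$. By \eqref{bad},
\begin{equation}\label{e1}
 h_i(R)\le C\,\P_{t'}\bigl(\cA_u(4\ell,8d)\cap\mathcal G\bigr)
 +C(K^{-2-c}+\theta^c)\,h .
\end{equation}

\step{(iii)}{From the annulus to the edge $e$.}
Suppose that $\cA_u(4\ell,8d)\cap\mathcal G$ occurs, with arms $U$ and $V$, and
let $g$ be the virtual edge. The two arms cannot meet the same open cluster of
the undirected annulus. So we may assume that both paths of $U$ cross it in
$W_1$, and both paths of $V$ cross it in $W_2$.

Each of the four paths also meets $M$. This gives $a,b'\in M\cap U$ and
$a',b\in M\cap V$ such that $a\to W_1\to b'$ and $a'\to W_2\to b$ in
$\Lambda_{4d}(0)$. When $g$ is closed, there is no path from $a$ to $b$ or from
$a'$ to $b'$. Hence $\Delta_gH\ge1$.

The event $\mathcal G\cap\{\Delta_gH\ge1\}$ is determined by the tracing and by
the edges outside $\Lambda_{K\ell/2}(u)$. Given these, (P3) shows that $e$ is
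pivotal for $\{W_1\leftrightarrow W_2\}$ with probability at least
$c_\theta\alpha(4\ell)$. In that case $\Delta_eH=\Delta_gH$. Therefore
\begin{equation}\label{e2}
 c_\theta\,\alpha(4\ell)\,\P_{t'}\bigl(\cA_u(4\ell,8d)\cap\mathcal G\bigr)
 \le\E_{t'}\Delta_eH .
\end{equation}

\step{(iv)}{Restoring the diodes.}
Move the parameters linearly from $t'$ to $t^\sigma$. Let $f\ne e$ be an edge of
$\Lambda_{K\ell/2}(u)$. By Lemma \ref{L:arms}, $\Delta_f\Delta_eH=0$ unless
$\cA_u(K\ell,d)$ occurs, and this event is independent of $M$. Condition on the
edges outside $\Lambda_{K\ell}(u)$ and apply \eqref{moments} to each term of
$H$. Along the whole interpolation this gives
\[
 \E\Delta_f\Delta_eH\le C\alpha(|f-u|)\,\alpha(K\ell)\,h .
\]
By \eqref{russo}, \eqref{spread} and \eqref{m},
\begin{equation}\label{e3}
 \E_{t'}\Delta_eH-\E_{t^\sigma}\Delta_eH
 \le C\sigma_i\frac{m(K\ell)}{m(L)}\,\alpha(K\ell)\,h
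 \le CK^2\eta\,\alpha(\ell)\,h .
\end{equation}

\step{(v)}{Summing over the scales.}
Combining \eqref{e1}--\eqref{e3}, we obtain
\[
 h_i(R)\le\frac{C}{c_\theta\,\alpha(\ell)}\,\E_{t^\sigma}\Delta_eH
 +C\Bigl(K^{-2-c}+\theta^c+\frac{K^2\eta}{c_\theta}\Bigr)h .
\]
Choose $K$, then $\theta$, then $\eta$, so that the coefficient of $h$ is at
most $\frac12(32K)^{-2}$. From now on $C$ may depend on these three absolute
constants. Multiplying by $(R/\ell)^2=(32K)^2(d/\ell_{i+1})^2$ gives
\[
 q_i(R)\le\frac{Cd^2}{m(\ell)}\,\E_{t^\sigma}\Delta_eH+\tfrac12\,q_{i+1}(d).
\]
Average this over $\sigma\in[\sigma_{i+1},\sigma_i]$ and over the edges $e$ of
$\Lambda_d(0)$, with weights $w_e\,d\sigma$. By \eqref{spread}, the total weight
is at least $\frac12\sigma_i\kappa d^2/m(L)=\frac12\eta\kappa d^2/m(\ell)$.
Hence
\[
 q_i(R)\le C\int_{\sigma_{i+1}}^{\sigma_i}\sum_{e\subset\Lambda_d(0)}
 w_e\,\E_{t^\sigma}\Delta_eH\,d\sigma+\tfrac12\,q_{i+1}(R/32).
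\]
Sum over all $i$ with $\ell_{i+1}\le d$, and use \eqref{integral}. The remaining
terms of $Q(R)$ are bounded in number, and each is at most $(32K)^2$. Thus
$Q(R)\le C+\frac12Q(R/32)$. Since $Q(R)=0$ for $R<\ell_0$, there is an absolute
constant $C_0$ with $Q(R)\le C_0$ for all $R$.

\step{(vi)}{Conclusion.}
Disjoint annuli are independent and $\sigma_j$ is decreasing. So for
$i\le j\le k$,
\[
 q_i(\ell_k)\le q_i(\ell_j)\,q_j(\ell_k)\le C_0\,q_j(\ell_k).
\]
Summing over $j$ gives $(k-i)q_i(\ell_k)\le C_0^2$. With
$k_0:=\lceil2C_0^2\rceil$, we get $q_i(\ell_{i+k_0})\le\frac12$ for every $i$,
and hence $q_0(\ell_{jk_0})\le2^{-j}$. It follows that
$h_0(R)\le C(L/R)^{2+c}$ for $R\ge\ell_0$. Since $t\ge\sigma_0w$ and
$\ell_0=r_\theta L$, this proves the lemma.
\end{proof}

\begin{lemma}\label{L:bdry}
Let $T=(D,I,J)$ be rectilinear, $1\le d\le Cn$ and $1\le p\le n$. If $y$ runs
over a $d$-net of $n\partial D$ and $z$ runs over a translate of $p\Z^2$, then
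\begin{align*}
 \sum_y\P_0\bigl(\Lambda_{3d}(y)\text{ is pivotal for }X_T\bigr)&\le C(d/n)^c,\\
 \sum_z\P_0\bigl(\Lambda_{p}(z)\text{ is pivotal for }X_T\bigr)&\le C\,m(n)/m(p).
\end{align*}
\end{lemma}

\begin{proof}
Suppose that the distance from $y$ to the nearest corner, or end of $nI$ or
$nJ$, lies in $[(j-1)d,jd)$. There are $O(1)$ such points $y$ for each $j\ge1$.
If $\Lambda_{3d}(y)$ is pivotal, there are three alternating arms in a
half-plane from radius $3d$ to radius $cjd$. They are dual, open, dual if $y$
lies on $nI\cup nJ$, and open, dual, open otherwise. There is also an open arm
from radius $Cjd$ to radius $cn$, because $I$ and $J$ are disjoint. By (P2), the
first sum is at most $C\sum_jj^{-2}(jd/n)^c\le C(d/n)^c$, where we take $c<1$.

For the second sum, group the points $z$ by their dyadic distance $d\ge4p$ from
the boundary, as in the proof of Theorem \ref{T:univ}. A pivotal box
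$\Lambda_p(z)$ has four arms to radius $d/4$, and lies in a pivotal box
$\Lambda_{3d}(y)$. By the first bound and (P1), the sum is at most
\[
 C\sum_d\Bigl(\frac dp\Bigr)^2\alpha(p,d)\Bigl(\frac dn\Bigr)^c
 \le C\sum_d\frac{m(d)}{m(p)}\Bigl(\frac dn\Bigr)^c\le C\frac{m(n)}{m(p)} .
 \qedhere
\]
\end{proof}

\begin{lemma}\label{L:oneway}
Let $X=\ind{A\to B}$ and $\bar X=\ind{B\to A}$, in a graph that contains
$\Lambda_r(z)$ and has no terminals in its interior. Let the edges outside this
box have any undirected law, independent of the inside. Inside the box, let the
parameter be $\tau$ on $\Lambda_{r/8}(z)$ and $0$ elsewhere. Put
$s(\tau):=\P(X=1,\bar X=0)$, and let $\nu$ be the expected number of edges of
$\Lambda_{r/8}(z)$ that are pivotal for $X$. Then
\[
 \tau\nu-C\bigl(\tau m(r)\bigr)^2\le s(\tau)\le C\tau m(r).
\]
\end{lemma}

\begin{proof}
We have $s=\E X-\E(X\bar X)$ and $s(0)=0$. By \eqref{russo},
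\[
 s'=\sum_e\E\Delta_e(X\bar X),\qquad
 s''=-\sum_{e\ne f}\E\Delta_f\Delta_e(X\bar X),
\]
with sums over the edges of $\Lambda_{r/8}(z)$. In an undirected configuration,
$\Delta_e(X\bar X)=1$ exactly when $e$ is pivotal for $X$. So $s'(0)=\nu$.
Finally, \eqref{moments} with $R=r/2$ and \eqref{m} give $s'\le Cm(r)$ and
$|s''|\le Cm(r)^2$.
\end{proof}

The last lemma concerns undirected percolation only. It is the one place where
(P4) is used.

\begin{lemma}\label{L:cont}
\textup{(i)} For $\theta$ outside a countable set, and for all $K$ and $N$, the
$\P_0$-law of the network in Step 5 converges as $n\to\infty$. The image network
under $\varphi$ has the same limit law.

\textup{(ii)} Let $T$ be a channel in the domain of $\varphi$, and let $\eps>0$.
There are rectilinear channels $T^\pm$ in that domain such that
$X_{T^-}\le X_T\le X_{T^+}$ and $X_{\varphi T}\le X_{\varphi T^+}$ for large
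$n$, and $\limsup_n\E_0(X_{T^+}-X_{T^-})\le\eps$.
\end{lemma}

\begin{proof}
Rescale by $1/n$, and draw the interfaces as disjoint simple loops. The regions
between them are alternately open and dual. This colouring is determined by the
nesting up to a global exchange, which is a symmetry by self-duality. So (P4)
holds for the coloured loops too. Let $\mathcal L$ be a sample of the limit. We
claim that, almost surely, all locally finite systems of disjoint simple loops
that are close enough to $\mathcal L$ have the same network.

Let $D'$ be one of the finitely many closed regions involved: a collar, the
outer box of a collar, or some $D_i$ with some of the inner boxes removed. Call
the corners of $D'$ and the ends of $I_i$ and $J_i$ \emph{marked}. Almost
surely, $\mathcal L$ has the following two properties.
\begin{itemize}
\item No loop passes through a marked point, and each marked point is surrounded
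by arbitrarily small loops of both colours. This follows from RSW.
\item No point of $\partial D'$ is a common end of two non-overlapping pieces of
loops contained in $D'$. Such a point would have three arms in a half-plane, and
the exponent $2$ of this event exceeds the dimension of $\partial D'$. (For
slanted or curved boundaries one uses the conformal invariance of the limit.)
\end{itemize}

An \emph{excursion} is a piece of a loop that has its ends on $\partial D'$ and
otherwise lies in the interior of $D'$. Choose a small $\delta>0$ that is not
the diameter of any loop or excursion of $\mathcal L$. Call an excursion, or a
loop in $D'$, \emph{large} if its diameter exceeds $\delta$. By the second
property, a loop leaves $D'$ immediately at both ends of each excursion, and all
these ends are distinct. Hence the large curves of any system close enough to
$\mathcal L$ correspond bijectively to those of $\mathcal L$. Corresponding
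curves are uniformly close and homotopic in $D'$, and their ends come in the
same cyclic order. In particular the number of interfaces crossing a collar is
stable. So is the goodness of the collar, unless two endpoints are exactly at
the threshold distance. This has probability $0$ for all but countably many
$\theta$.

The large curves of such a system cut $D'$ into finitely many cells, and their
ends cut $\partial D'$ into intervals. Two intervals lie in different cells
exactly when some family of large curves has odd intersection number with every
path joining them; for the forward implication, take the boundary of one of the
cells. This condition depends only on the homotopy classes and the cyclic order.
So the cells and their colours are stable.

Each cell contains exactly one open or dual cluster of $D'$ that borders on its
large curves. The rest of the cell is cut off from this cluster by curves of
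diameter at most $\delta$. So the cluster meets $\partial D'$ within distance
$O(\delta)$ of every point of $\partial D'$ in the cell. Each cluster $W_1,W_2$
borders on a specified large excursion. Thus all connections in the network can
be read off from the cells, unless a macroscopic open cluster comes within
$O(\delta)$ of a marked point. The first property excludes this when $\delta$ is
small. This proves the claim.

Displacing the regions by $o(1)$ is equivalent to displacing the loops by
$o(1)$, so lattice rounding does not matter. By (P4), the network converges in
law to a function of $\mathcal L$. The same function gives the limit on the
triangular lattice. There it is determined by the loops in a Jordan domain
containing all the regions, and its description above is preserved by $\varphi$.
So (i) follows from the last statement in (P4).

For (ii), form $T^+$ by pushing $I$ and $J$ slightly into $D$ and the rest of
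$\partial D$ slightly outwards. Form $T^-$ by doing the opposite. We can arrange
that $T^\pm$ are rectilinear, and are images of $T$ under homeomorphisms
$\psi^\pm$ that are uniformly close to the identity. Every curve crossing $T^-$
then contains a curve crossing $T$, and every curve crossing $T$ contains one
crossing $T^+$, in both cases with a positive margin. This is preserved by
$\varphi$, and gives the inequalities for large $n$. Finally, apply the claim,
with no collars, to the images of the loops under $(\psi^\pm)^{-1}$. It shows
that $\limsup_n\P_0(X_{T^+}\ne X_{T^-})$ tends to $0$ as $\psi^\pm$ tend to the
identity.
\end{proof}

\end{document}
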